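\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\R}{\mathbb R}
\newcommand{\sP}{\mathsf P}

\begin{document}

\title[Collapsing Ricci flows with bounded scalar curvature]{Precompactness of collapsing solutions to the Ricci flow under a scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glickenstein proved that Ricci flows with uniform bounds on the curvature tensor and all its derivatives subconverge to a family of metric spaces, even when they collapse. We show that a uniform bound on the scalar curvature suffices. Nothing is assumed about injectivity radius, volume, entropy or diameter. The convergence is uniform on the closed time interval, with an optimal modulus of continuity in time. We then study the local geometry of the limit. Its tangent cones are $\RCD(0,n)$ spaces, and its time slices are rectifiable, with one and the same dimension at almost every point and at every time.
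\end{abstract}

\maketitle

\section{Introduction}

Suppose that we rescale a Ricci flow about a sequence of points, near a singular time or as $t\to\infty$, and wish to pass to a limit. Hamilton's compactness theorem \cite{Ha} provides one when both the curvature tensor and the injectivity radius are controlled. Glickenstein \cite{Gl} removed the second requirement. His main theorem concerns complete pointed flows on $[0,T]$ with $|\Rm|\le1$ and $|\nabla^j\Rm|\le C_j$ for all $j$. It gives a subsequence that converges at every time in the pointed Gromov--Hausdorff sense, and it describes the limit locally as the quotient of a smooth Ricci flow by a pseudogroup of isometries. Lott \cite{Lo} recast these limits as flows on \'etale groupoids. In this paper we keep only a bound on the scalar curvature $R$.

Flows with bounded scalar curvature are well understood when they do not collapse. Assuming a lower bound on Perelman's entropy, Bamler and Zhang \cite{BZ1,BZ2} proved distance distortion estimates, Gaussian heat kernel bounds and Gromov--Hausdorff precompactness. Bamler \cite{Ba1} described the limits; see Chen--Wang \cite{CW} for the K\"ahler case. The closest work in the collapsing case is that of Huang \cite{Hu}, who treats closed manifolds whose initial diameter, doubling constant and Poincar\'e constant are controlled. He obtains Gromov--Hausdorff limits of positive time slices, and a distortion estimate that degenerates at scales much smaller than the diameter. Bamler's compactness theory \cite{Ba3} needs no curvature hypothesis, but it uses a weaker topology built from conjugate heat kernels, and the accompanying structure theory \cite{Ba4,FL} again requires an entropy bound.

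As in \cite{BZ2}, our limit is a single space carrying a family of pseudo-distances. Given pointed flows $(M_i,g_i(t),p_i)$, let $d^i_t$ be the distance function of $g_i(t)$. Let $\mu^i_t$ be its volume measure divided by the volume at time $0$ of the unit ball about $p_i$.

\begin{definition}
The flows \emph{converge uniformly} to $(X,d_t,\mu_t,p)$ if the spaces $(M_i,\sup_t d^i_t,p_i)$ converge to a proper metric space $(X,p)$ in the pointed Gromov--Hausdorff sense and, along this convergence,
\begin{enumerate}
\item $d^i_t$ converges to the pseudo-distance $d_t$, uniformly on bounded sets and uniformly in $t$;
\item $\mu^i_t$ converges weakly to $\mu_t$ for every $t$.
\end{enumerate}
The \emph{time slice} $X_t$ is the quotient $X/\{d_t=0\}$ with the induced distance and measure.
\end{definition}

\begin{theorem}[Main Theorem]\label{main}
Let $(M_i^n,g_i(t),p_i)$, $t\in[0,T]$, be complete pointed solutions to the Ricci flow. Assume that each has bounded curvature, with a bound that may depend on $i$, and that
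\[
|R(g_i(t))|\le\Lambda\qquad\text{for all $i$ and $t$.}
\]
Then a subsequence converges uniformly to a limit $(X,d_t,\mu_t,p)$ with the following properties.
\begin{enumerate}
\item For all $s,t\in[0,T]$,
\[
|d_t-d_s|\le C(n,\Lambda,T)\,(1+d_s)\,|t-s|^{1/2},\qquad \mu_t\le e^{\Lambda|t-s|}\mu_s .
\]
Each $X_t$ is the pointed measured Gromov--Hausdorff limit of $(M_i,d^i_t,\mu^i_t,p_i)$.
\item Below a scale $r(n,\Lambda,T)$, each $X_t$ is doubling and satisfies a Poincar\'e inequality, and the heat kernels converge to a kernel with two-sided Gaussian bounds. The constants depend only on $n$. The limit heat flow does not increase Lipschitz constants.
\item Every tangent cone of every $X_t$ is an $\RCD(0,n)$ space.
\item There is an integer $0\le k\le n$, the same for all $t\in[0,T]$, such that $\R^k$ is the unique tangent cone of $X_t$ at $\mu_t$-almost every point. Up to a null set, $X_t$ is a countable union of Borel sets that are bi-Lipschitz to subsets of $\R^k$ and on which $\mu_t\ll\mathcal H^k$.
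\end{enumerate}
\end{theorem}

Since $R\ge-n/(2t)$ on any such flow, an upper bound on $R$ alone gives the same conclusions on $[\varepsilon,T]$. The doubling and Poincar\'e conditions assumed in \cite{Hu} turn out to be automatic, even at $t=0$. The last assertion of (2) is a weak form of the super Ricci flow inequality \cite{MT}. Part (4) is the counterpart of the theorems of Cheeger--Colding \cite{CC} and Colding--Naber \cite{CN}, although here the Ricci curvature has no uniform lower bound. It also shows that the flow cannot change the dimension to which a sequence collapses.

Under the hypotheses of \cite{Gl} our slices are the limits found there, so the description by local quotients still applies. Under ours, smooth convergence of local covers can fail. Section \ref{examples} shows this. It also shows that neither side of the bound on $R$ can be dropped, and that the exponent $1/2$ in our distortion estimate is optimal on $[0,T]$. We do not decide whether the exponent improves away from $t=0$. Nor do we claim that the slices are homeomorphic to each other; a recent preprint \cite{OA} constructs closed flows that become singular while $R$ stays bounded.

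The proof avoids Perelman's on-diagonal lower bound for the heat kernel, which is too weak under collapse. Instead we transport Lipschitz functions both forward and backward in time. To prove that the dimension is constant, we show that the entropy of the heat kernel at scale $r$ has weak derivatives bounded independently of $r$, while the entropy itself behaves like $k\log r$.

\section{Notation and Background}

By a \emph{flow} we mean a complete connected Ricci flow $(M^n,g(t))$ on an interval of length $T$, with bounded curvature and $|R|\le\Lambda$. We write $d_t$, $B_t(x,r)$ and $dg_t$ for distance, balls and volume measure, and $V_t(x,r)$ for the volume of $B_t(x,r)$ at time $t$. Note that $dg_t\le e^{\Lambda|t-s|}dg_s$. The Lipschitz constant for $d_t$ is $\Lip_t$, and
\[
\lip f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)}.
\]
Constants $C,c>0$ depend only on $n$. Put
\[
\tau_0=\min\{\varepsilon_n/\Lambda,\;T/4\},\qquad r_0=\sqrt{\tau_0},
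\]
where $\varepsilon_n$ is a small dimensional constant. Unless stated otherwise, $\tau=|t-s|\le\tau_0$.

Let $\Box=\partial_t-\Delta$, and let $K(x,t;y,s)$, $s<t$, be its fundamental solution. Set
\[
P_{s,t}f(x)=\int K(x,t;\cdot,s)f\,dg_s,\qquad P^*_{s,t}f(y)=\int K(\cdot,t;y,s)f\,dg_t .
\]
Then $P_{s,t}1=1$, $e^{-\Lambda\tau}\le P_{s,t}^*1\le e^{\Lambda\tau}$, and Duhamel's formula reads $\partial_\sigma P_{\sigma,t}F(\sigma)=P_{\sigma,t}\Box F$. The bound on $\Rm$ enters no constant. It serves only to justify maximum principles and integrations by parts on noncompact manifolds, through the usual estimates for $K$ and its derivatives \cite{CTY}. At the initial time one argues by continuity.

If $\Box u=\Box v=0$, then
\begin{equation}\label{ident}
\begin{gathered}
\Box\langle\nabla u,\nabla v\rangle=-2\langle\nabla^2u,\nabla^2v\rangle,\qquad
\Box\Delta u=2\langle\Rc,\nabla^2u\rangle,\\
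\Box\frac{|\nabla u|^2}{u}=-2u|\nabla^2\log u|^2\quad(u>0),\qquad \Box R=2|\Rc|^2 .
\end{gathered}
\end{equation}
Consequently $|\nabla P_{s,t}f|\le P_{s,t}|\nabla f|$ and
\begin{equation}\label{energy}
\int_s^tP_{\sigma,t}|\Rc|^2\,d\sigma\le\Lambda,\qquad
2\int_s^tP_{\sigma,t}|\nabla^2u|^2\,d\sigma\le P_{s,t}|\nabla u(s)|^2 .
\end{equation}
We need two known estimates. Neither involves noncollapsing.

\begin{lemma}\label{known}
{\rm(a) \cite[Theorem 3.3]{Zh}} If $\Box u=0$ and $0<u\le a$ on $(s,t]$, then $\tau|\nabla\log u|^2\le\log(a/u)$ at time $t$. Hence
\[
u(x,t)^2\le a\,u(y,t)\exp\big(d_t(x,y)^2/2\tau\big).
\]
{\rm(b) \cite[Section 5]{Ba2}} For $w=K(x,t;\cdot,s)$ we have $\int|\nabla w|^2w^{-1}dg_s\le n/(2\tau)+\Lambda$.
\end{lemma}

We also need some facts about metric measure spaces. Tangent cones are always taken in the measured sense. A \emph{PI space} is a complete metric measure space that, for all sufficiently small radii $r$, is doubling and satisfies
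\begin{equation}\label{PI}
\fint_{B(x,r)}|u-u_{B(x,r)}|\le Cr\Big(\fint_{B(x,Cr)}(\lip u)^2\Big)^{1/2}
\end{equation}
for Lipschitz $u$. With uniform constants, this property passes to pointed measured Gromov--Hausdorff limits \cite{Ch,Ke}.

\begin{theorem}\label{charts}
A PI space $(X,d,\mu)$ is covered, up to a null set, by countably many Borel sets $U$, each with a Lipschitz map $\Phi\colon X\to\R^{k}$, $k=k(U)$, such that the following hold.
\begin{enumerate}
\item[(a)] {\rm\cite{Ch}} For each Lipschitz $f$ and almost every $x\in U$ there is a unique $\zeta\in\R^k$ with $\lip(f-\zeta\cdot\Phi)(x)=0$.
\item[(b)] {\rm\cite{CKS}} For almost every $x\in U$ there is a norm on $\R^k$ with this property. Every blow-up $\hat\Phi\colon Y\to\R^k$ of $\Phi$ at $x$ is $1$-Lipschitz, and for each unit vector $v$ there is a unit speed line in $Y$ along which $\hat\Phi$ has constant velocity $v$.
\item[(c)] {\rm\cite{DMR}} $\Phi_\#(\mu|_U)$ is absolutely continuous with respect to Lebesgue measure.
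\end{enumerate}
\end{theorem}

The condition $\RCD(0,n)$ is the synthetic form of ``$\Rc\ge0$ and dimension at most $n$''. It is preserved under rescaling and limits. By the splitting theorem \cite{Gi}, such a space is a metric measure product $\R^l\times Z$ with $l\le n$, where $Z$ is a point or an $\RCD(0,n-l)$ space containing no line. We verify the condition by the following criterion, in which $\Gamma$ denotes the carr\'e du champ.

\begin{theorem}[\cite{AGS,EKS}]\label{BE}
Let $(Y,d,\mu)$ be proper and doubling. Let $\mathcal E$ be a strongly local symmetric Dirichlet form on $L^2(\mu)$ with mass preserving semigroup $\sP_\tau$. Suppose that for $f\in L^2$ and $0\le\varphi\in L^2\cap L^\infty$,
\begin{equation}\label{BEineq}
\partial_\alpha^2\int(\sP_\alpha f)^2\,\sP_{\tau-\alpha}\varphi\,d\mu\ge\frac4n\int(\partial_\alpha\sP_\alpha f)^2\,\sP_{\tau-\alpha}\varphi\,d\mu
\end{equation}
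as distributions on $(0,\tau)$. Then $\sP_\tau(f^2)-(\sP_\tau f)^2\le2\tau\sP_\tau\Gamma(f)$ on the domain of $\mathcal E$. Suppose also that $d$ is the intrinsic distance of $\mathcal E$, and that bounded functions with $\Gamma(f)\le1$ have continuous representatives. Then $Y$ is $\RCD(0,n)$ and $\sP_\tau$ is its heat flow.
\end{theorem}

\section{Ricci flow estimates}

In this section we fix one flow. The first lemma is a version for Lipschitz data of an estimate of Bamler and Zhang \cite[Lemma 3.1]{BZ1}. The device of absorbing $\Rc$ by means of $\Box R$ is theirs; see also \cite{ZZ}.

\begin{lemma}\label{forward}
Let $s<t$, $\Lip_sf\le L$ and $u(\sigma)=P_{s,\sigma}f$. Then for $s<\sigma\le t$,
\begin{equation}\label{commute}
|\Delta u(t)-P_{\sigma,t}\Delta u(\sigma)|\le L\sqrt{2\Lambda}.
\end{equation}
Moreover $|\Delta u(t)|\le CL/\sqrt\tau$ and $|u(t)-f|\le CL\sqrt\tau$. If $f$ is smooth with bounded derivatives, then $|P_{s,t}\Delta f|\le CL/\sqrt\tau$.
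\end{lemma}

\begin{proof}
The difference in \eqref{commute} equals $2\int_\sigma^tP_{\sigma',t}\langle\Rc,\nabla^2u\rangle\,d\sigma'$, so \eqref{commute} follows from \eqref{energy} and Cauchy--Schwarz. By \eqref{energy}, the average of $P_{\sigma,t}|\Delta u(\sigma)|$ over $\sigma\in(s,t)$ is at most $L\sqrt{n/2\tau}$. This bounds $\Delta u=\partial_tu$, and integration in time bounds $u-f$. For the last claim let $\sigma\to s$ in \eqref{commute}.
\end{proof}

To go backward in time we need to integrate $|\Rc|$ against the forward kernel. The result is a space-time analogue of the Kato condition studied for static metrics in \cite{CMT}.

\begin{lemma}\label{kato}
For $s<t$ we have $\int_s^tP^*_{s,\sigma}|\Rc|\,d\sigma\le C\sqrt{\Lambda\tau}$.
\end{lemma}

\begin{proof}
Shift time so that $s=0$, and let $v=K(\cdot,\cdot\,;y,0)$. Its mass is at most $2$. Put
\[
I(\sigma)=\int\frac{|\nabla v|^2}{v}\,dg_\sigma,\qquad Q(\sigma)=\int v|\nabla^2\log v|^2\,dg_\sigma .
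\]
By \eqref{ident}, $I'\le-2Q+\Lambda I$. Also $I=-\int v\Delta\log v\le\sqrt{2nQ}$. Thus $I'\le-I^2/n+\Lambda I$, which gives $I\le C/\sigma$ and then $\int_{a/2}^aQ\le C/a$ for $a\le\tau$. Since $\Delta v=v(\Delta\log v+|\nabla\log v|^2)$,
\[
\int_{a/2}^a\!\int|\Delta v|\le\int_{a/2}^a\big(\sqrt{2nQ}+I\big)\le C .
\]
Now integrate the identity
\[
\frac d{d\sigma}\int Rv=2\int|\Rc|^2v+2\int R\,\Delta v-\int R^2v
\]
to get $\int_{a/2}^a\int|\Rc|^2v\le C\Lambda$. Hence $\int_{a/2}^a\int|\Rc|\,v\le C\sqrt{\Lambda a}$. Sum over $a=2^{-j}\tau$.
\end{proof}

We define an operator $H_{s,t}$ carrying functions at time $s$ to functions at time $t$, for either order of $s$ and $t$. If $s\le t$, let $H_{s,t}=P_{s,t}$. If $s>t$, let $H_{s,t}f=w(t)$, where
\[
\Box^-w:=-\partial_\sigma w-\Delta w=0,\qquad w(s)=f .
\]
In both cases $H_{s,t}1=1$. Let $h(x,t;y,s)$ be the kernel of $H_{s,t}$ with respect to $dg_s(y)$. Since $P^*$ is the solution operator of $\Box^-+R$, the maximum principle gives
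\begin{equation}\label{sym}
h(x,t;y,s)\le e^{\Lambda\tau}\,h(y,s;x,t)
\end{equation}
for either order of $s$ and $t$.

\begin{proposition}\label{both}
There is $\eta=1+C\sqrt{\Lambda\tau}\le2$ such that, for either order of $s,t$ and $L=\Lip_sf$,
\begin{align}
|\nabla H_{s,t}f|^2&\le\eta\,H_{s,t}|\nabla f|^2,\label{grad}\\
|H_{s,t}f-f|&\le CL\sqrt\tau,\label{drift}\\
|\log H_{s,t}e^f-f|&\le C(L\sqrt\tau+L^2\tau).\label{exp}
\end{align}
\end{proposition}

\begin{proof}
Let $w(\sigma)=H_{s,\sigma}f$. We already know \eqref{grad} and \eqref{drift} for $s<t$, so suppose $t<s$. Bochner's formula gives
\[
\Box^-|\nabla w|^2=-2|\nabla^2w|^2-4\Rc(\nabla w,\nabla w).
\]
We correct the last term by Khasminskii's argument. Solve $\Box^-J=4|\Rc|J$ on $[t,s]$ with $J(s)=1$. Duhamel's formula, \eqref{sym} and Lemma \ref{kato} give $1\le J\le1+C\sqrt{\Lambda\tau}\sup J$. So $J\le\eta$ if $\varepsilon_n$ is small. A direct computation gives
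\[
\Box^-\frac{|\nabla w|^2}{J}\le-\frac2J\Big(|\nabla^2w|-\frac{|\nabla w||\nabla J|}{J}\Big)^2\le0,
\]
and \eqref{grad} follows.

Next, $\Box w=-2\Delta w$, so
\[
f=w(s)=P_{t,s}w(t)-2\int_t^sP_{\sigma,s}\Delta w(\sigma)\,d\sigma .
\]
Each $w(\sigma)$ is $2L$-Lipschitz at time $\sigma$. By Lemma \ref{forward}, the first term is within $CL\sqrt\tau$ of $w(t)$, and the integrand is at most $CL/\sqrt{s-\sigma}$ in absolute value. This proves \eqref{drift}.

For either order of $s$ and $t$, the function $\exp(w+2L^2|\sigma-s|)$ is a supersolution. With Jensen's inequality this gives $e^{w(t)}\le H_{s,t}e^f\le e^{w(t)+2L^2\tau}$, and \eqref{exp} follows from \eqref{drift}.
\end{proof}

\begin{corollary}\label{distance}
For either order of $s$ and $t$,
\[
d_s\le(1+C\sqrt{\Lambda\tau})\,d_t+C\sqrt\tau .
\]
\end{corollary}

\begin{proof}
Apply \eqref{grad} and \eqref{drift} to $f=d_s(x,\cdot)$.
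\end{proof}

We record a weighted consequence. Let $s\le\sigma\le t$ and $\Lip_t\log\omega\le L$. By \eqref{sym}, \eqref{exp} and \eqref{energy}, there is $C'=C'(n,L\sqrt\tau)$ such that
\begin{equation}\label{weight}
\omega/C'\le P^*_{\sigma,t}\omega\le C'\omega,\qquad
\int_s^t\!\int|\Rc|^2\omega\,dg_\sigma\,d\sigma\le C'\Lambda\int\omega\,dg_t .
\end{equation}

\begin{proposition}\label{gauss}
If $A\ge1$ and $|t-s|\le r^2\le\tau_0$, then
\begin{equation}\label{growth}
V_t(x,Ar)\le e^{CA}\,V_s(x,r).
\end{equation}
For either order of $s\neq t$, and with $d$ either of $d_s(x,y)$ and $d_t(x,y)$,
\begin{equation}\label{gaussian}
\frac{c\,e^{-Cd^2/\tau}}{V_t(x,\sqrt\tau)}\le h(x,t;y,s)\le\frac{C\,e^{-cd^2/\tau}}{V_t(x,\sqrt\tau)} .
\end{equation}
\end{proposition}

\begin{proof}
We first prove doubling. Choose times $t_1$ and $t_2=t_1+\delta r^2$, one of which is $t$, where $\delta=\delta(n)$ is small. By Corollary \ref{distance},
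\[
B_{t_1}(x,r/4)\subset B_t(x,r),\qquad B_t(x,2r)\subset B_{t_2}(x,5r).
\]
Let $f=(1-4d_{t_1}(x,\cdot)/r)_+$ and $u=P_{t_1,t_2}f$. Then $u(x)\ge1/2$ by \eqref{drift}, so $u\ge c$ on $B_{t_2}(x,5r)$ by Lemma \ref{known}(a). Since $\int u\,dg_{t_2}\le2\int f\,dg_{t_1}$, we get $V_t(x,2r)\le CV_t(x,r)$. On a length space, doubling below scale $r$ implies at most exponential growth above it. With Corollary \ref{distance}, this gives \eqref{growth}.

By \eqref{sym}, \eqref{growth} and Corollary \ref{distance}, it suffices to prove \eqref{gaussian} for $s<t$ and $d=d_t(x,y)$. Let $v=K(\cdot,\cdot\,;y,s)$, $a(\tau)=\sup v(\cdot,s+\tau)$ and $r=\sqrt\tau$. Lemma \ref{known}(a) on $[s+\tau/2,t]$ gives
\begin{equation}\label{harn}
v(x,t)^2\le a(\tau/2)\,v(x',t)\exp\big(d_t(x,x')^2/\tau\big).
\end{equation}
For $\lambda\ge0$, \eqref{sym} and \eqref{exp} give
\begin{equation}\label{moment}
\int v(\cdot,t)\,e^{\lambda d_t(\cdot,y)/r}\,dg_t\le Ce^{C\lambda^2}.
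\end{equation}
Multiply \eqref{harn} by $e^{\lambda d_t(x',y)/r}$ and integrate over $x'\in B_t(x,r)$. This yields
\begin{equation}\label{step}
v(x,t)^2\,V_t(x,r)\le C\,a(\tau/2)\,e^{C\lambda^2-\lambda d/r}.
\end{equation}
Take $\lambda$ to be a large dimensional constant and use \eqref{growth}. Then $b(\tau)=a(\tau)V_s(y,\sqrt\tau)$ satisfies $b(\tau)^2\le Cb(\tau/2)$. Since $b$ is bounded as $\tau\to0$, iteration gives $b\le C$. Optimizing $\lambda$ in \eqref{step} now gives the upper bound.

The mass of $v(\cdot,t)$ is at least $1/2$. By \eqref{moment}, at least half of it lies in $B_t(y,Cr)$, so $v(x_0,t)\ge c/V_s(y,r)$ at some point $x_0$ of this ball. Applying \eqref{harn} to the pair $(x_0,x)$ gives the lower bound.
\end{proof}

Gradients do not pass to limits well, so we introduce the normalized variance
\[
E_{s,t}f=\frac{H_{s,t}(f^2)-(H_{s,t}f)^2}{2|t-s|}.
\]

\begin{proposition}\label{variance}
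For either order of $s,t$ and for $\sigma$ strictly between them,
\begin{equation}\label{var}
\eta^{-1}|\nabla H_{s,t}f|^2\le E_{s,t}f\le\eta\,H_{s,t}|\nabla f|^2,\qquad
E_{s,t}f\le\eta^2H_{\sigma,t}E_{s,\sigma}f .
\end{equation}
Every time slice satisfies \eqref{PI} for $r\le cr_0$.
\end{proposition}

\begin{proof}
By Duhamel's formula, $E_{s,t}f$ is the average of $H_{\sigma',t}|\nabla H_{s,\sigma'}f|^2$ over $\sigma'$ between $s$ and $t$. So the first two inequalities follow from \eqref{grad}. The average over $\sigma'$ between $s$ and $\sigma$ equals $H_{\sigma,t}E_{s,\sigma}f$. For the remaining $\sigma'$ we have $|\nabla H_{s,\sigma'}f|^2\le\eta^2H_{\sigma,\sigma'}E_{s,\sigma}f$. This proves the third.

Now work at a fixed time $s$. For $\rho\le r_0$ choose $t$ with $|t-s|=\rho^2$. By \eqref{gaussian} and \eqref{var}, every Lipschitz $F$ satisfies
\begin{equation}\label{tail}
\fint_{B(z,\rho)}|F-F_{B(z,\rho)}|^2\le C\rho^2\,H_{s,t}|\nabla F|^2(z).
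\end{equation}
It remains to localize the right side. Let $u$ be smooth, let $d=d(x,y)\le cr_0$, and let $A$ be large. Put
\[
\mathcal M(z)^2=\sup_{\rho\le4Ad}\fint_{B(z,\rho)}|\nabla u|^2,
\]
and take $q>\mathcal M(x)+\mathcal M(y)$. Let $\chi$ be a cutoff function equal to $1$ on $B(x,Ad)$ and supported in $B(x,2Ad)$. Let $F$ be the distance from $x$ for the length element $(\chi|\nabla u|+q)\,d\ell$.

By \eqref{growth} and \eqref{gaussian}, $H_{s,t}|\nabla F|^2\le Cq^2$ at $x$ and at $y$, with $C$ independent of $A$. Telescoping \eqref{tail} over dyadic balls about $x$ and $y$ gives $F(y)\le C_1qd$. Fix $A>C_1$. A curve from $x$ that leaves $B(x,Ad)$ has weighted length at least $Aqd$, so almost minimizing curves from $x$ to $y$ stay where $\chi=1$. Therefore $|u(x)-u(y)|\le F(y)$, and so
\[
|u(x)-u(y)|\le C_1d\,(\mathcal M(x)+\mathcal M(y)).
\]
Average over $x$ and $y$ in a ball. The weak $(1,1)$ maximal inequality, applied to $|\nabla u|^2$, bounds the mean of $\mathcal M$ and gives \eqref{PI}.
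\end{proof}

The next lemma says that at small scales the heat kernel hardly notices the motion of the metric.

\begin{lemma}\label{static}
Let $s<t$ and $0\le a\le\tau\le\tau_0/2$, with $t+a$ in the time interval. Then
\[
|P_{s+a,t+a}f-P_{s,t}f|\le C\sqrt{\Lambda\tau}\,\sup|f| .
\]
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$. We may assume $f\in C_c^\infty$ and $|f|\le1$. Fix $x$. For $b\in[0,a]$ let $u=P_{s+b,\cdot}f$ and $w=K(x,t+b;\cdot,\cdot)$. Then
\[
\frac d{db}P_{s+b,t+b}f(x)=\Delta u(x,t+b)-P_{s+b,t+b}\Delta f(x)
=2\int_{s+b}^{t+b}\!\!\int\langle\Rc,\nabla^2u\rangle\,w\,dg_\sigma\,d\sigma .
\]
By \eqref{var}, $|\nabla u|^2\le1/(\sigma-s-b)$. So the later half of the time interval contributes at most $C\sqrt\Lambda$, by \eqref{commute}. On the earlier half we integrate by parts and obtain
\[
-\iint w\,\langle\nabla R,\nabla u\rangle-2\iint\Rc(\nabla u,\nabla w).
\]
From $\Box R^2=4R|\Rc|^2-2|\nabla R|^2$ and $\Box u^2=-2|\nabla u|^2$ we get $\iint|\nabla R|^2w\le3\Lambda^2$ and $\iint|\nabla u|^2w\le1$. So the first term is at most $C\Lambda$ in absolute value.

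For the second term let $\omega=e^{-\lambda d_{t+a}(x,\cdot)}/V_t(x,1)$, with $\lambda=\lambda(n)$ so large that $\int\omega\,dg_{t+a}\le C$. On the earlier half, $w\le C\omega$ by \eqref{gaussian}. Put $e(\sigma)^2=\int|\Rc|^2\omega\,dg_\sigma$. This function does not depend on $b$, and $\int_s^{t+a}e^2\le C\Lambda$ by \eqref{weight}. By Lemma \ref{known}(b), the second term is bounded by
\[
C\int_{s+b}^{s+b+1/2}(\sigma-s-b)^{-1/2}\,e(\sigma)\,d\sigma .
\]
By Fubini's theorem, the integral of this over $b$ is at most $C\int_s^{t+a} e\le C\sqrt\Lambda$.
\end{proof}

Finally, fix $\tau$ and consider the entropy
\[
S(x,t)=-\int K(x,t;\cdot,t-\tau)\log K(x,t;\cdot,t-\tau)\,dg_{t-\tau}.
\]
Up to an additive constant this is the pointed Nash entropy, whose gradient is at most $C/\sqrt\tau$ by \cite{Ba2}. We need bounds that, on average, do not degenerate as $\tau\to0$. (A related estimate for the time derivative, along the $G_2$-Laplacian flow, appears in \cite{HY}.) For a tensor field $F$ write
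\[
[F](x,t)=\Big(\frac1\tau\int_{t-\tau}^tP_{\sigma,t}|F|^2(x)\,d\sigma\Big)^{1/2}.
\]

\begin{lemma}\label{entropy}
We have $|S-\log V_t(x,\sqrt\tau)|\le C$. If $\varphi$ solves $\Box\varphi=0$ on $[t-\tau,t]$ and has bounded derivatives, then at time $t$
\[
|\partial_tS|\le\Lambda+C[\Rc],\qquad
|\langle\nabla\varphi,\nabla S\rangle|\le P_{t-\tau,t}|\Delta\varphi|+C[\nabla^2\varphi].
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{growth} and \eqref{gaussian}. Fix $(x,t)$ and put $s=t-\tau$. Let $\psi=\log K(x,t;\cdot,s)$, regarded as a fixed function, and let $v=P_{s,\cdot}\psi$. By \eqref{energy} and Lemma \ref{known}(b),
\begin{equation}\label{hessv}
\int_s^tP_{\sigma,t}|\nabla^2v|^2(x)\,d\sigma\le C/\tau .
\end{equation}
Differentiate under the integral defining $S$, using $\partial_tK=\Delta_xK$, $\partial_sK=-\Delta_yK+RK$ and $\int K\,dg_s=1$. At the point $(x,t)$ we find $\nabla S=-\nabla v$ and
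\[
\partial_tS=-\Delta v+P_{s,t}\Delta\psi-P_{s,t}R=-2\int_s^tP_{\sigma,t}\langle\Rc,\nabla^2v\rangle\,d\sigma-P_{s,t}R .
\]
Moreover
\[
P_{s,t}\langle\nabla\varphi,\nabla\psi\rangle(x)=\int\langle\nabla\varphi,\nabla_yK\rangle\,dg_s=-P_{s,t}\Delta\varphi(x).
\]
So the first identity in \eqref{ident} gives, at $(x,t)$,
\[
\langle\nabla\varphi,\nabla S\rangle=P_{s,t}\Delta\varphi+2\int_s^tP_{\sigma,t}\langle\nabla^2\varphi,\nabla^2v\rangle\,d\sigma .
\]
Both estimates now follow from \eqref{hessv} and Cauchy--Schwarz.
\end{proof}

\section{Convergence of metric spaces}

\begin{proposition}\label{compact}
Under the hypotheses of Theorem \ref{main}, a subsequence converges uniformly, and the limit satisfies {\rm(1)} and {\rm(2)}.
\end{proposition}

\begin{proof}
Iterating Corollary \ref{distance} gives the distance estimate in (1) on each $M_i$. In particular $D_i=\sup_td^i_t$ satisfies $D_i\le C(n,\Lambda,T)(1+d^i_t)$ for every $t$.

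Given $\rho,\varepsilon>0$, there are finitely many times $t_j$, independent of $i$, such that $D_i\le\max_jd^i_{t_j}+\varepsilon$ on the $D_i$-ball of radius $\rho$ about $p_i$. For each $j$, \eqref{growth} lets us cover this ball by a bounded number of sets of $d^i_{t_j}$-diameter at most $\varepsilon$. The common refinement of these covers has bounded cardinality, and its members have $D_i$-diameter at most $2\varepsilon$. By Gromov's criterion, a subsequence of $(M_i,D_i,p_i)$ converges to a proper space $(X,p)$.

The functions $d^i_t(x,y)$ are equicontinuous in $(x,y,t)$ on bounded sets, so they subconverge. The measures $\mu^i_t$ are locally uniformly bounded by \eqref{growth}. We arrange convergence at a dense set of times, and $\mu^i_t\le e^{\Lambda|t-s|}\mu^i_s$ then gives it at all times. Since $d^i_t$-bounded sets are $D_i$-bounded, the slices converge to $X_t$. Hence $X_t$ is a proper length space, and it is a PI space by Propositions \ref{gauss} and \ref{variance}.

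Now normalize the kernels $h_i$ as densities with respect to $\mu^i_s$. On $\{0<|t-s|\le\tau_0\}$ they are locally uniformly bounded by \eqref{gaussian}. For $\sigma$ between $s$ and $t$ we have $h_i(\cdot,t;y,s)=H_{\sigma,t}h_i(\cdot,\sigma;y,s)$. So they are locally equicontinuous in $x$ by \eqref{var}, and in $t$ by \eqref{drift}. The same reproduction formula and \eqref{sym} give
\[
h_i(x,t;y,s)=e^{O(\Lambda|\sigma-s|)}\,H_{\sigma,s}\big(h_i(x,t;\cdot,\sigma)\big)(y).
\]
Fixing $\sigma$ close to $s$, we see that they are locally equicontinuous in $(y,s)$ as well. A subsequence therefore converges locally uniformly, and the limit satisfies \eqref{gaussian}.

By \eqref{gaussian}, $H_{s,t}f_i\to H_{s,t}f$ locally uniformly whenever $f_i\to f$ locally uniformly with a uniform exponential growth bound. Every $d_s$-Lipschitz function on $X$ is such a limit of functions with the same Lipschitz constant, by McShane's formula applied to finite nets. Thus $\Lip_tP_{s,t}f\le\Lip_sf$ on $X$.
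\end{proof}

The same approximation shows that the limit satisfies \eqref{drift}, the bound $\Lip_tH_{s,t}f\le\eta\Lip_sf$, and
\begin{equation}\label{limvar}
(\lip H_{s,t}f)^2\le\eta\,E_{s,t}f,\qquad E_{s,t}f\le\eta\,(\Lip_sf)^2,\qquad E_{s,t}f\le\eta^2H_{\sigma,t}E_{s,\sigma}f .
\end{equation}
In the first inequality $\lip$ is taken in $X_t$, and $f$ need only be continuous on $X$ with at most exponential growth. By a diagonal argument, a sequence of rescaled limits also subconverges, together with its kernels, to a limit of smooth flows.

\section{Local theory}

Rescale a limit parabolically about a time $t$ by factors tending to infinity, and move $t$ to $0$. The scalar curvature bound tends to zero. After passing to a subsequence, the time intervals eventually contain every compact part of a half-line $\mathcal I$ with endpoint $0$. So the following proposition proves part (3) of Theorem \ref{main}.

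\begin{proposition}\label{blowup}
Consider pointed flows with $\Lambda_j\to0$ whose time intervals eventually contain every compact part of $\mathcal I$. A subsequence converges, on each such part, to a limit $(Y,d,\mu)$ that does not depend on time. This space is $\RCD(0,n)$, and $H_{s,t}$ converges to its heat flow at time $|t-s|$.
\end{proposition}

\begin{proof}
Here $\tau_0\to\infty$ and $\eta\to1$. Apply Proposition \ref{compact} on a compact interval. The limit measure $\mu$ does not depend on time. By Lemma \ref{static}, the limit of $P_{s,t}$ depends only on $t-s$; call it $\sP_{t-s}$.

Let $a,b$ be interior times and $f=d_a(y,\cdot)$. For small $\tau$ we have $E_{b-\tau,b}f=E_{a,a+\tau}f\le1$, so $\sP_\tau f$ is $1$-Lipschitz for $d_b$ by \eqref{limvar}. On the other hand $\sP_\tau f=P_{a,a+\tau}f\to f$ by \eqref{drift}. Hence $d_a\le d_b$. By symmetry and continuity, all the $d_t$ coincide. The limit space is thus independent of the interval, and a diagonal argument gives a mass preserving Markov semigroup $(\sP_\tau)_{\tau>0}$ on a doubling space $(Y,d,\mu)$.

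\emph{Symmetry.} Let $f$ belong to the space $\Lip_c$ of compactly supported Lipschitz functions. Choose uniformly Lipschitz $f_j\to f$ with uniformly bounded supports, and let $u_j=P_{s,\cdot}f_j$. By Lemma \ref{forward}, $\Delta u_j(t)$ is uniformly bounded for $t$ away from $s$, and it differs by $o(1)$ from $P_{\sigma,t}\Delta u_j(\sigma)$. For $t$ away from $\sigma$, the latter functions are equicontinuous by \eqref{var} and \eqref{drift}. Therefore
\begin{equation}\label{lapconv}
\Delta u_j=\partial_tu_j\longrightarrow\partial_t\sP_{t-s}f\qquad\text{locally uniformly for }t>s .
\end{equation}
Apply Green's formula to two such solutions with different starting times. In the limit, the function $F(\alpha,\beta)=\int\sP_\alpha f\,\sP_\beta f'\,d\mu$ satisfies $\partial_\alpha F=\partial_\beta F$. So $F(\tau,0)=F(0,\tau)$, and $\sP_\tau$ is symmetric. By \eqref{sym}, the backward operators converge to $\sP_\tau$ as well.

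\emph{The Dirichlet form.} The semigroup is strongly continuous by \eqref{drift}, and its form is $\mathcal E(f)=\lim_{\tau\to0}\int E_\tau f\,d\mu$, where $E_\tau=E_{s,s+\tau}$. By \eqref{limvar} and \eqref{gaussian}, its domain contains $\Lip_c$. The functions $\sP_\tau f$ with $f\in\Lip_c$ span a core. They are Lipschitz and vanish at infinity, so truncation shows that $\Lip_c$ is a core. Thus $\mathcal E$ is regular. It has no jump part by \eqref{gaussian}, and no killing part because $\sP_\tau1=1$. So it is strongly local. For $f\in\Lip_c$ the energy measure is the weak limit of $(E_\tau f)\mu$, whence $\Gamma(f)\le(\Lip f)^2$.

\emph{The curvature condition.} By \eqref{ident},
\[
\partial_\sigma^2P_{\sigma,t}(u_j^2)=4P_{\sigma,t}|\nabla^2u_j|^2\ge\frac4nP_{\sigma,t}(\Delta u_j)^2 .
\]
By \eqref{lapconv} this gives \eqref{BEineq} for $f\in\Lip_c$, and by density for $f\in L^2$. Now let $f$ be bounded with $\Gamma(f)\le1$. The first part of Theorem \ref{BE} gives $E_\tau f\le1$. The first inequality in \eqref{limvar} extends to bounded measurable functions, because the kernel is continuous. So $\sP_\tau f$ is $1$-Lipschitz, and $f$ has a $1$-Lipschitz representative. It follows that $d$ is the intrinsic distance of $\mathcal E$, and Theorem \ref{BE} applies.
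\end{proof}

Next we show that a Euclidean factor of a blow-up is detected by Lipschitz functions on the slice itself.

\begin{lemma}\label{rank}
Suppose that $\rho_j\to0$ and $(X_t,\rho_j^{-1}d_t,y_j)$ converges to a product $\R^l\times Z$. Then there are Lipschitz maps $u_j\colon X_t\to\R^l$ such that the set
\[
\{y\in B(y_j,\rho_j):\ \lip(\xi\cdot u_j)(y)>0\ \text{ for all }\xi\in\R^l\setminus\{0\}\}
\]
has relative measure tending to $1$.
\end{lemma}

\begin{proof}
Rescale as above, and let $\theta\in\{1,-1\}$ lie in $\mathcal I$. Below, $o(1)$ refers to $j\to\infty$. The projection $z$ of the limit onto $\R^l$ satisfies $\sP_\tau z=z$ and $E_\tau(\xi\cdot z)=|\xi|^2$.

Choose uniformly $d_\theta$-Lipschitz maps $f_j\to z$, and put $u_j=H_{\theta,0}f_j$. These maps are uniformly $d_0$-Lipschitz and converge to $z$. By \eqref{limvar}, uniformly on bounded sets,
\[
\lip(\xi\cdot u_j)^2\le\eta\,E_{\theta,0}(\xi\cdot f_j)\le(1+o(1))|\xi|^2 .
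\]

Fix $j$, and let $\sigma\to0$ along a sequence between $0$ and $\theta$. Consider the quadratic forms $q_\sigma(y)\colon\xi\mapsto E_{0,\sigma}(\xi\cdot u_j)(y)$. They are uniformly bounded. By \eqref{gaussian}, their limit points as $\sigma\to0$ depend only on the values of $u_j$ near $y$. Extend $\xi\cdot u_j$ from a neighborhood of $y$ without increasing its Lipschitz constant, and apply \eqref{limvar}. We find that every limit point $q$ of $q_\sigma(y)$ satisfies
\begin{equation}\label{qupper}
q(\xi)\le(1+o(1))|\xi|^2,
\end{equation}
uniformly for $y$ in bounded sets. Also, $E_{0,\sigma}f(y)\le H_{0,\sigma}|f-f(y)|^2(y)/2|\sigma|$, so \eqref{gaussian} gives
\begin{equation}\label{qlip}
q(\xi)\le C\lip(\xi\cdot u_j)(y)^2 .
\end{equation}

Let $\bar q=\limsup_{\sigma\to0}\tr q_\sigma$. The third inequality in \eqref{limvar}, the continuity of the kernel and Fatou's lemma give
\[
l-o(1)\le\sum_{a=1}^lE_{0,\theta}(u_j^a)(y_j)\le\eta^2H_{0,\theta}\,\bar q\,(y_j).
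\]
But $\bar q$ is uniformly bounded, and $\bar q\le l+o(1)$ on bounded sets by \eqref{qupper}. By \eqref{gaussian}, the set $\{\bar q>l-\frac12\}$ must have relative measure tending to $1$ in $B(y_j,1)$. At each point of this set, some limit point $q$ has trace greater than $l-\frac12$. For large $j$, \eqref{qupper} then forces $q$ to be positive definite, and \eqref{qlip} finishes the proof.
\end{proof}

\begin{proposition}\label{rect}
Let $(U,\Phi)$ be a $k$-dimensional chart of $X_t$, as in Theorem \ref{charts}. Then $\R^k$ is the unique tangent cone at almost every point of $U$. Up to a null set, $U$ is a countable union of Borel sets on which $\Phi$ is bi-Lipschitz and $\mu_t\ll\mathcal H^k$.
\end{proposition}

\begin{proof}
Let $x$ be a density point of $U$ at which Theorem \ref{charts}(b) holds. Let $\hat\Phi\colon Y\to\R^k$ be a blow-up at $x$. By Proposition \ref{blowup} we may write $Y=\R^l\times Z$, where $Z$ contains no line.

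For a unit covector $\xi$, the function $F=\xi\cdot\hat\Phi$ is $1$-Lipschitz and increases at unit speed along some line $\gamma$. This line is parallel to $\R^l$. For $a>0$,
\[
a-d(y,\gamma(a))\le F(y)-F(\gamma(0))\le d(y,\gamma(-a))-a .
\]
Letting $a\to\infty$ shows that $F$ is a linear function of the $\R^l$ coordinate. Thus $\hat\Phi$ factors through a linear surjection $\R^l\to\R^k$, and $l\ge k$.

Suppose that $l>k$ or that $Z$ is not a point. Then some tangent cone of $Y$ splits off $\R^{k+1}$; in the second case, blow up at an interior point of a segment in $Z$ and use the splitting theorem. A diagonal argument gives $y_j\to x$ and $\rho_j\to0$ such that $(X_t,\rho_j^{-1}d_t,y_j)$ converges to this cone, while $U$ has relative measure tending to $1$ in $B(y_j,\rho_j)$. Lemma \ref{rank} provides a Lipschitz map $u\colon X_t\to\R^{k+1}$ and a subset of $U$ of positive measure on which $\lip(\xi\cdot u)>0$ for all $\xi\ne0$. This contradicts Theorem \ref{charts}(a), since the $k+1$ differentials of the components of $u$ are linearly dependent.

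So $Y=\R^k$ and $\hat\Phi$ is injective. As this holds for every blow-up at $x$,
\[
\liminf_{y\to x}\frac{|\Phi(y)-\Phi(x)|}{d_t(x,y)}>0 .
\]
Hence almost all of $U$ is covered by the sets
\[
\{x\in U:\ |\Phi(y)-\Phi(x)|\ge d_t(x,y)/j\ \text{ whenever }d_t(x,y)<1/j\},\qquad j\in\mathbb N .
\]
Cut the $j$th set into pieces of diameter less than $1/j$. On each piece $\Phi$ is bi-Lipschitz, and Theorem \ref{charts}(c) gives $\mu_t\ll\mathcal H^k$ there.
\end{proof}

It remains to show that $k$ depends neither on the chart nor on the time. Put
\[
k_\tau(x,t)=\frac{\log\mu_t(B_t(x,\sqrt\tau))}{\log\sqrt\tau}.
\]
Where $\R^k$ is the unique tangent cone, $\mu_t(B_t(x,2r))/\mu_t(B_t(x,r))\to2^k$. So for each $t$ the limit $k(x,t)=\lim_{\tau\to0}k_\tau(x,t)$ exists almost everywhere. It equals the dimension of the chart, and lies in $\{0,\dots,n\}$.

For static spaces, constancy of the dimension is due to Colding--Naber \cite{CN} and Bru\`e--Semola \cite{BS}. The latter differentiate the Green function along Sobolev vector fields, and Lemma \ref{entropy} plays a similar role here. Ren \cite{Re} has recently used the Nash entropy to study the dimension of regular points in the static setting.

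\begin{lemma}\label{gronwall}
Fix $t_1<T$ and put $t_2=\min\{T,t_1+\tau_0\}$. Let $\rho$ be the $d_{t_1}$-distance from a nonempty compact set $\Omega$, and let $\varphi(t)=P_{t_1,t}e^{-L\rho}$ with $L\ge L_0(n,\Lambda,T)$. For $\kappa\in\R$ put $G(t)=\int\varphi\,(\kappa-k)\,d\mu_t$. Then for $t_1\le s\le t\le t_2$,
\[
|G(t)-G(s)|\le\Lambda\int_s^t\!\int\varphi\,|\kappa-k|\,d\mu_\sigma\,d\sigma .
\]
\end{lemma}

\begin{proof}
We first work on $M_i$, with the measures $\mu^i_t$, and with $\rho$ the distance from a compact set approximating $\Omega$. Constants $C'$ are independent of $i$ and of the small parameter $\tau$.

We have $|\nabla\varphi|\le L\varphi$, and $\varphi$ is comparable to $e^{-L\rho}$ at all times by \eqref{exp}. By \eqref{growth}, $\int(1+\rho)^2\varphi\le C'$ if $L_0$ is large. Integrating the third identity in \eqref{ident} over $M_i\times[t_1,t_2]$ gives $\iint\varphi|\nabla^2\log\varphi|^2\le C'$. Together with \eqref{weight} for $\omega=\varphi(t_2)$, this yields
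\[
\iint\frac{|\nabla^2\varphi|^2}{\varphi}+\iint\varphi\,|\Rc|^2\le C'.
\]
Now use Fubini's theorem and the first part of \eqref{weight} for $\omega=\varphi^{\pm1}$. Over the interval $[t_1+\tau,t_2]$ we obtain
\[
\iint\frac{[\nabla^2\varphi]^2}{\varphi}+\iint\varphi\,[\Rc]^2+\iint P_{t-\tau,t}|\Delta\varphi|\le C'.
\]
By Lemma \ref{entropy} and Cauchy--Schwarz,
\begin{equation}\label{key}
\int_{t_1+\tau}^{t_2}\!\int\big(|\langle\nabla\varphi,\nabla S\rangle|+\varphi\,|\partial_tS|\big)\,d\mu^i_t\,dt\le C' .
\end{equation}

Let $N=(S-\log V_0(p_i,1))/\log\sqrt\tau$. Then
\[
\frac d{dt}\int\varphi\,(\kappa-N)\,d\mu^i_t=\int\big(\langle\nabla\varphi,\nabla N\rangle-\varphi\,\partial_tN-R\,\varphi\,(\kappa-N)\big)\,d\mu^i_t .
\]
Integrating from $s+\tau$ to $t$ and using \eqref{key}, we get
\[
\bigg|\Big[\int\varphi\,(\kappa-N)\,d\mu^i_\sigma\Big]_{\sigma=s+\tau}^{\sigma=t}\bigg|
\le\Lambda\int_{s+\tau}^t\!\int\varphi\,|\kappa-N|\,d\mu^i_\sigma\,d\sigma+\frac{C'}{|\log\tau|}.
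\]
By Lemma \ref{entropy} and doubling, both $N$ and $k_\tau$ differ by at most $C/|\log\tau|$ from
\[
\frac1{\log\sqrt\tau}\log\int\big(2-d^i_\sigma(x,\cdot)/\sqrt\tau\big)_+\,d\mu^i_\sigma ,
\]
which converges locally uniformly as $i\to\infty$. So the last inequality holds on $X$ with $k_\tau$ in place of $N$.

Finally let $\tau\to0$. By \eqref{growth}, we have $|k_\tau|\le C'(1+\rho)$ and $|k_\tau(\cdot,s+\tau)-k_\tau(\cdot,s)|\le C/|\log\tau|$. Dominated convergence gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{compact}, \ref{blowup} and \ref{rect}, we need only show that $k$ is constant. Let $\kappa$ be the largest value that $k(\cdot,t)$ takes on a set of positive measure, among all $t<T$. With this $\kappa$, every function $G$ in Lemma \ref{gronwall} is nonnegative before time $T$. Gronwall's inequality gives
\begin{equation}\label{G}
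G(t)\le e^{\Lambda|t-s|}G(s)\qquad\text{for }s,t\in[t_1,t_2],\ s,t<T,\text{ in either order.}
\end{equation}

Choose $t_1<T$ and a compact set $\Omega\subset X_{t_1}$ of positive measure on which $k(\cdot,t_1)=\kappa$. As $L\to\infty$ we have $G(t_1)\to0$, while $\varphi(t)\ge P_{t_1,t}1_\Omega>0$ for $t>t_1$. So $k(\cdot,t)=\kappa$ almost everywhere for all $t\in(t_1,t_2)$.

Now take any interval $[t_1,t_2]$ as in Lemma \ref{gronwall}. Since $\varphi>0$, \eqref{G} shows that if $k=\kappa$ almost everywhere at one of its times before $T$, then the same holds at all of them. Using overlapping intervals, we reach every $t<T$.

For the final time, Lemma \ref{gronwall} now gives $G(T)=G(t_1)=0$ whenever $t_1$ is close to $T$. Let $t_1\to T$ and then $L\to\infty$. We obtain $\int_\Omega(\kappa-k)\,d\mu_T=0$ for every compact $\Omega\subset X_T$. So $k(\cdot,T)=\kappa$ almost everywhere as well.
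\end{proof}

\section{Examples}\label{examples}

We close with three examples that mark the limits of the theorem.

\begin{example}
The exponent $1/2$ in Corollary \ref{distance} is optimal.
\end{example}

On $(\R/2\pi\mathbb Z)^3$ consider metrics of the form
\[
g=a(x,t)^2dx^2+e^{2b(x,t)}dy^2+e^{-2b(x,t)}dz^2
\]
(compare \cite{LS}). Here $R=-2|\nabla b|^2$, and the Ricci flow reduces to $\Box b=0$ and $\partial_ta=2|\nabla b|^2a$. Start with $a=1$ and $b=\varepsilon\sin(x/\varepsilon)$, where $1/\varepsilon$ is a large integer. The bounds $|b|\le\varepsilon$ and $|\nabla b|\le1$ are preserved. Thus $-2\le R\le0$, and the flow exists for all time by the Hamilton--Ivey estimate. The initial Ricci curvature has eigenvalues as large as $\pm1/\varepsilon$, so no compactness theorem that assumes a Ricci bound applies to this family.

By symmetry, $b$ vanishes on $\pi\varepsilon\mathbb Z$ at all times. For $t\le1$ the intervals between these zeros have length at most $C\varepsilon$. On each of them, integrating with respect to arclength,
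\[
\frac d{dt}\int b^2=-2\int(1-b^2)|\nabla b|^2\le-c\,\varepsilon^{-2}\int b^2 .
\]
Since $|\nabla b|\le1$, we have $\sup|b|^3\le C\int b^2\le C\varepsilon^3e^{-ct/\varepsilon^2}$. So $|b|\le\varepsilon/2$ at time $t=A\varepsilon^2$, with $A$ independent of $\varepsilon$. Choose $x_0$ with $b(x_0,0)=-\varepsilon$. The distance between $(x_0,0,0)$ and $(x_0,1,0)$ is $e^{-\varepsilon}$ at time $0$ and at least $e^{-\varepsilon/2}$ at time $t$. Hence $d_t-d_0\ge c\sqrt t$.

\begin{example}
Smooth convergence of local covers can fail.
\end{example}

Let $g$ be the Eguchi--Hanson metric. The stationary flows $i^{-1}g$ have $R=0$ and converge to $\R^4/\{\pm1\}$. Their curvature blows up near the vertex. Convergence in the sense of $C^\infty$ local submersions, as in \cite{Gl}, would bound the curvature on a ball of fixed radius. So that conclusion does not extend to our setting.

\begin{example}
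Both sides of the scalar curvature bound are needed.
\end{example}

The flows starting from hyperbolic space of curvature $-i$ have $R<0$, and their initial slices have no convergent subsequence. The cigar solutions
\[
\frac{\varepsilon^2(dx^2+dy^2)}{e^{4t/\varepsilon^2}+x^2+y^2}
\]
have $R>0$. A point at distance $1$ from the tip at time $0$ is within distance $\varepsilon$ of it at time $\varepsilon$, so no sequence with $\varepsilon\to0$, based at the tips, converges uniformly. Finally, round spheres that become extinct at time $T+1/i$ satisfy $0<R\le n/(2(T-t))$. Their limit has dimension $n$ for $t<T$ and dimension $0$ at time $T$. So part (4) fails even under a Type I bound.

\end{document}
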